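\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hm}{\mathcal{H}^m}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sd}{\mathbin{\triangle}}
\allowdisplaybreaks

\begin{document}
\title[Volume-preserving mean curvature flow in every dimension]{Rate of convergence for volume-preserving mean curvature flow and a sharp Alexandrov inequality in every dimension}
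\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with the long-time behavior of flat flows, the weak solutions to volume-preserving mean curvature flow obtained by minimizing movements. Their convergence to unions of balls is known in $\R^2$ and $\R^3$, by arguments confined to those dimensions. We prove that, in every dimension $n\geq3$, each flat flow approaches the set of finite unions of equal balls. If there is only one ball, or if the balls stay apart, the flow converges exponentially at every rate below the one given by linearization. The proof has parallels with an energy method of Akagi and Maekawa for fast diffusion. Its core is a \emph{quantitative gradient inequality} for the perimeter, with the optimal constant, in which the gradient is measured by the area measure of the moving boundary. We also show that sets of bounded perimeter whose mean curvature is almost constant merely in $L^1$ are close to unions of balls.
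\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Let $n\geq3$ and $m:=n-1$. We consider sets $E(t)\subset\R^n$ moving by the \emph{volume-preserving mean curvature flow},
\begin{equation}\label{flow}
V=\bar H-H\ \mbox{ on }\partial E(t),\qquad E(0)=E_0.
\end{equation}
Here $V$ is the outer normal velocity, $H$ is the sum of the principal curvatures (positive for balls), and $\bar H$ is the average of $H$ over $\partial E(t)$. Smooth solutions keep their volume and dissipate the perimeter $P$:
\begin{equation}\label{diss}
\frac{\mathrm d}{\mathrm dt}P(E(t))=-\int_{\partial E(t)}(H-\bar H)^2\dd\Hm .
\end{equation}
Since singularities can occur, we work with \emph{flat flows}. These are limits of the time discretization of \cite{ATW,LS}, adapted to \eqref{flow} in \cite{MSS,Ju} (see Definition \ref{D:flat}). Throughout, we assume that
\begin{equation}\label{hypo}
E_0\mbox{ is a bounded set of finite perimeter},\qquad |E_0|=|B_1|.
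\end{equation}
For $N\in\N$, let $\B_N$ be the family of unions of $N$ disjoint open balls of radius $r_N:=N^{-1/n}$. Each member has volume $|B_1|$ and perimeter $P_N:=N^{1/n}P(B_1)$. We write $\B_N(d)$ for the members whose balls are at mutual distance at least $d$.

We begin with the \emph{qualitative} theory. By Alexandrov's theorem, the smooth bounded equilibria of \eqref{flow} are unions of equal balls. Delgadino and Maggi \cite{DM} extended this to sets of finite perimeter. To identify limits of a flow, however, one needs compactness for sets on which $H-\bar H$ is small, and \eqref{diss} provides smallness only in $L^2$. Compactness is known when $H-\bar H$ is small in $L^\infty$ \cite{CM}, when it is small in $L^2$ and $H$ has a positive lower bound \cite{DMMN}, and when no perimeter is lost in the limit \cite{DM}. Julin and Niinikoski \cite{JN} removed these side conditions and proved a quantitative result for smallness in $L^{n-1}$. They deduced that flat flows approach unions of balls for $n=2,3$, which are the dimensions where $L^2$ controls $L^{n-1}$.

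We turn to \emph{quantitative} results. Exponential convergence is classical for convex or nearly spherical smooth data \cite{Hu,ES}. For a fixed time step it holds in every dimension \cite{MPS}, with constants depending on the step. For flat flows, the decisive tool is the inequality
\begin{equation}\label{PL}
P(E)-P(B_1)\leq C\int_{\partial E}(H-\bar H)^2\dd\Hm,\qquad |E|=|B_1|.
\end{equation}
It holds for $C^1$-small graphs over the sphere \cite{KM,MPS}, but a flat flow is not known to be such a graph. Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} proved a global version of \eqref{PL} in the plane, together with exponential convergence of planar flat flows. Julin, Morini, Oronzio and Spadaro \cite{JMOS} proved \eqref{PL} in $\R^3$ under the condition $P(E)\leq P_2-\delta$, and obtained exponential convergence when the limiting balls are at positive distance. Their proof uses the Gauss--Bonnet theorem and the theory of the Willmore energy.

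For $n\geq4$ the $L^2$ norm of $H$ is supercritical. A set with $H-\bar H$ small in $L^2$ may carry long thin tubes, and cannot be parametrized over a sphere. To our knowledge, neither \eqref{PL} nor any convergence of flat flows from general data has been established in these dimensions. The purpose of this paper is to prove both.

Our aim of an optimal constant and rate comes from the work of Akagi and Maekawa \cite{AM} on fast diffusion, where a similar difficulty arises. In that problem the sharp rate of Bonforte and Figalli \cite{BF} depended on uniform convergence of the ratio of the solution to its profile, which is unavailable for sign-changing solutions. The idea of \cite{AM} is to measure the gradient of the energy in the $L^2$ norm weighted by the \emph{current state}, and never to compare this weight pointwise with the limiting one. Compactness in a weak norm is enough to carry over the low part of the spectrum. Negative modes are then discarded, and the constant in the gradient inequality is set by the least positive eigenvalue. In our problem the moving weight is the area measure of $\partial E$, which is typically singular with respect to that of the limiting spheres. The least positive eigenvalue of the Jacobi operator $-\Delta-m$ on the unit sphere is $n+1$.

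Our main result is the following.

\begin{theorem}[Convergence of flat flows]\label{T:flow}
Let $n\geq3$, assume \eqref{hypo}, and let $E(t)$ be a flat flow starting from $E_0$.
\begin{enumerate}
\item[(i)] There is $N\in\N$ such that
$$
\inf_{F\in\B_N}|E(t)\sd F|\to0\quad\mbox{and}\quad P(E(t))\to P_N\quad\mbox{as }t\to\infty.
$$
\item[(ii)] Suppose that, for some $d>0$,
\begin{equation}\label{sep}
\liminf_{t\to\infty}\ \inf_{F\in\B_N(d)}|E(t)\sd F|=0.
\end{equation}
Then there is $F_\infty\in\B_N$ such that, for every $0<\gamma<(n+1)/r_N^2$,
$$
|E(t)\sd F_\infty|\leq C_\gamma e^{-\gamma t},\qquad P(E(t))-P_N\leq C_\gamma e^{-2\gamma t}\quad\mbox{for }t\geq0 .
$$
\end{enumerate}
Condition \eqref{sep} is automatic if $N=1$, and hence whenever $P(E_0)<P_2$.
\end{theorem}

The theorem rests on two results about a single set. They are stated for \emph{admissible} sets (Definition \ref{D:adm}), a class containing all bounded open sets with $C^2$ boundary.

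\begin{theorem}[Sharp Alexandrov inequality]\label{T:GI}
Let $n\geq3$ and let $E$ be admissible with $|E|=|B_1|$.
\begin{enumerate}
\item[(i)] For each $\delta>0$ there is $C=C(n,\delta)$ such that \eqref{PL} holds whenever $P(E)\leq P_2-\delta$.
\item[(ii)] For all $N\in\N$ and $d,\kappa>0$ there is $\delta=\delta(n,N,d,\kappa)>0$ such that
$$
P(E)-P_N\leq\left(\frac{r_N^2}{2(n+1)}+\kappa\right)\int_{\partial E}(H-\bar H)^2\dd\Hm,
$$
provided that $P(E)\leq P_N+\delta$ and $|E\sd F|\leq\delta$ for some $F\in\B_N(d)$.
\end{enumerate}
The threshold $P_2$ in {\rm(i)} and the constant $r_N^2/(2(n+1))$ in {\rm(ii)} are optimal.
\end{theorem}

\begin{theorem}[Almost constant mean curvature in $L^1$]\label{T:cpt}
Let $n\geq3$. For all $C_0,\delta>0$ there is $\vep>0$ with the following property. If $E$ is admissible, $|E|=|B_1|$, $P(E)\leq C_0$ and $\int_{\partial E}|H-\lambda|\dd\Hm\leq\vep$ for some $\lambda\in\R$, then
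$$
|E\sd F|+|P(E)-P_N|\leq\delta\quad\mbox{for some }N\in\N\mbox{ and }F\in\B_N.
$$
\end{theorem}

Even for $n=3$, the range of exponents in Theorem \ref{T:flow}, the constant in Theorem \ref{T:GI}, and the use of $L^1$ in Theorem \ref{T:cpt} go beyond the results quoted above.

\begin{remark}[What is not proved]
If \eqref{sep} fails for every $d>0$, so that some balls touch in the limit, we obtain only part (i) of Theorem \ref{T:flow}. We do not reach the endpoint $\gamma=(n+1)/r_N^2$. Distances between sets are measured in $L^1$, whereas \cite{JN} also controls the Hausdorff distance.
\end{remark}

The paper has five sections. Section \ref{S:pre} collects known facts. Theorem \ref{T:cpt} is proved in Section \ref{S:cpt}. Section \ref{S:GI} contains the gradient inequality and the proof of Theorem \ref{T:GI}. Section \ref{S:rate} is devoted to Theorem \ref{T:flow}.

\bigskip
\noindent{\bf Notation.} We write $B_s(x)$ for open balls in $\R^n$, $S^m$ for the unit sphere, and $\alpha_m$ for the volume of the unit ball of $\R^m$. For a set $E$, we put $\Sigma:=\partial E$, and denote by $\nu$ the outer unit normal and by $\mu$ the restriction of $\Hm$ to $\Sigma$. The tangential divergence is $\dv_\Sigma X:=\dv X-\nu\cdot(\nabla X)\nu$. The letters $c,C$ stand for positive constants that may change from line to line.

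\section{Preliminaries}\label{S:pre}

For $n\geq8$ the sets produced by the time discretization may have singular points. We therefore use the following class.

\begin{definition}[Admissible set]\label{D:adm}
A bounded open set $E$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item There is a compact set $\mathrm{Sing}\subset\Sigma$ with $\mathcal H^{n-3}(\mathrm{Sing})=0$ such that, near each point of $\Sigma\setminus\mathrm{Sing}$, the set $E$ is the region on one side of a $C^2$ hypersurface.
\item $H\in L^1(\mu)$, and $\mu(B_s(x))\leq C_Es^m$ for all $x$ and $s$, with some constant $C_E$.
\end{itemize}
\end{definition}

None of our estimates depends on $C_E$. Cutting off near $\mathrm{Sing}$, one obtains the first variation formula
\begin{equation}\label{FV}
\int\dv_\Sigma X\dd\mu=\int H\,X\cdot\nu\dd\mu\quad\mbox{for }X\in C^1_c(\R^n;\R^n).
\end{equation}
We shall use Allard's compactness theorem for integral varifolds and the Michael--Simon inequality \cite{Al,Si}, as well as the next two results.

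\begin{lemma}[Monotonicity formula, {\cite[\S17]{Si}}]\label{L:mono}
Let $x\in\Sigma\setminus\mathrm{Sing}$, and suppose that $\int_{B_s(x)}|H|\dd\mu\leq\Lambda\mu(B_s(x))$ for $0<s\leq R$. Then $\Theta(s):=e^{\Lambda s}\mu(B_s(x))/(\alpha_ms^m)$ is nondecreasing on $(0,R]$, $\Theta(0+)=1$, and
$$
\int_{B_s(x)}\frac{((z-x)\cdot\nu(z))^2}{|z-x|^{m+2}}\dd\mu(z)\leq\alpha_m(\Theta(s)-1).
$$
\end{lemma}

\begin{theorem}[\cite{DM}]\label{T:DM}
Let $E$ have finite perimeter and $0<|E|<\infty$. If
$$
\int_{\partial^*E}\dv_{\partial^*E}X\dd\Hm=\lambda\int_E\dv X\dd x\quad\mbox{for all }X\in C^1_c(\R^n;\R^n),
$$
then $\lambda>0$ and $E$ is, up to a null set, a finite union of disjoint balls of radius $m/\lambda$.
\end{theorem}

We now describe the time discretization. Let $d_E$ be the signed distance from $\partial E$, negative in $E$, and put $D(G,E):=\int_{G\sd E}|d_E|\dd x$. For $\tau>0$ consider
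\begin{equation}\label{min}
\min\left\{P(G)+\tau^{-1}D(G,E)\colon|G|=|E|\right\}.
\end{equation}

\begin{definition}[Flat flow]\label{D:flat}
For $h>0$, let $E^h_0:=E_0$, and let $E^h_{k+1}$ be a minimizer of \eqref{min} with $E=E^h_k$ and $\tau=h$. Put $E^h(t):=E^h_{\lfloor t/h\rfloor}$. A family $E(t)$ is a \emph{flat flow} if $|E^{h_j}(t)\sd E(t)|\to0$ for all $t\geq0$ along some sequence $h_j\to0$.
\end{definition}

Flat flows exist under \eqref{hypo} by \cite{Ju}. The following facts are also taken from \cite{Ju}; see \cite{LS,MSS} for earlier versions.

\begin{lemma}[\cite{Ju}]\label{L:step}
Let $E$ be bounded with $P(E)\leq C_0$ and $|E|>0$, and let $\tau>0$ be small. Then \eqref{min} has a minimizer. Every minimizer $G$ has an admissible representative, and
\begin{equation}\label{EL}
H=\lambda-d_E/\tau\ \mbox{ on the regular part of }\partial G
\end{equation}
for some $\lambda\in\R$. Moreover, $|d_E|\leq C\sqrt\tau$ on $\partial G$, and for $x\in\partial G$ and $s\leq\sqrt\tau$,
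$$
\min\{|B_s(x)\cap G|,|B_s(x)\setminus G|\}\geq cs^n,\qquad cs^m\leq\Hm(\partial G\cap B_s(x))\leq Cs^m.
$$
The constants and the smallness of $\tau$ depend only on $n$, $|E|$ and $C_0$.
\end{lemma}

We record two standard consequences. First,
\begin{equation}\label{L2}
\int_{\partial G}d_E^2\dd\Hm\leq C\,D(G,E).
\end{equation}
Indeed, cover $\partial G\cap\{d_E\neq0\}$ by balls $B$ with centers $x\in\partial G$, radii $c|d_E(x)|$ and bounded overlap. In each ball, either $B\cap G$ or $B\setminus G$ lies in $G\sd E$. Hence $\int_{B\cap\partial G}d_E^2\leq C|d_E(x)|^{n+1}\leq C\int_{B\cap(G\sd E)}|d_E|$.

Second, for $k\geq1$ and $\ell\leq\sqrt h$, the lower area bound and Vitali's lemma give $|\{|d_{E^h_k}|\leq\ell\}|\leq C\ell$. Therefore every set $G$ satisfies
\begin{equation}\label{L1}
|G\sd E^h_k|\leq C\ell+\ell^{-1}D(G,E^h_k)\quad\mbox{for }0<\ell\leq\sqrt h .
\end{equation}

\section{Proof of Theorem \ref{T:cpt}}\label{S:cpt}

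We first explain the idea. The argument of \cite{JN} moves $\Sigma$ along its normals, and the Jacobian of this motion produces the power $|H|^{n-1}$. Instead, we slide the chords of $E$ along parallel lines with bounded speed, which costs only the $L^1$ norm of $H-\lambda$. This motion is a variant of Brock's continuous Steiner symmetrization \cite{Bro}. Its use for bounding a gradient from below follows \cite{CHVY,Sh}, which concern aggregation-diffusion equations. We find that the normals at the two ends of a chord are almost mirror images, and we then show that only spheres have this property.

\subsection{An inequality for chords}

Let $E$ be admissible, let $e\in S^m$, and let $\pi_e$ be the orthogonal projection onto $e^\perp$. The set $\mathrm{Sing}\cup\{\nu\cdot e=0\}$ is compact, and its projection is null by the area formula. Let $U_e$ be the complement of this projection in $e^\perp$. For $x'\in U_e$, the set $\{s\colon x'+se\in E\}$ is a finite union of intervals $(a_i,b_i)$ with disjoint closures, and $a_i,b_i$ are locally $C^2$ functions of $x'$. We call $(y,z)=(x'+a_ie,\,x'+b_ie)$ a \emph{chord} over $x'$. Put $w:=\tanh'>0$.

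\begin{lemma}\label{L:chord}
For every $e\in S^m$ and $\lambda\in\R$,
$$
\int_{U_e}\sum_{\mathrm{chords}}w\Big(\frac{(y+z)\cdot e}2\Big)\big|\pi_e(\nu(y)-\nu(z))\big|^2\dd x'\leq4\int|H-\lambda|\dd\mu .
$$
\end{lemma}

\begin{proof}
On each line over $U_e$, translate every interval so that its center obeys $\dot c=-\tanh c$. When two intervals touch, replace them by their union and continue by the same rule. Let $E^t$ be the resulting measurable set. The total length on each line is preserved. Since all speeds are at most $1$, a.e.\ point of $E^t\sd E$ is within distance $t$ of a point of $\Sigma$ on the same line.

\emph{Upper bound.} The distance between two centers, on the same line or on different lines, does not increase between merging times. Let $k$ be an even integrable function on $\R$, nonincreasing on $\R_+$. For two intervals $I,J$ of fixed lengths, $\int_I\int_Jk(s-s')$ is a nonincreasing function of the distance between their centers. Summing over the intervals on two lines, we see that
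$$
\iint\psi(\pi_ex)\,|1_{E^t}(x)-1_{E^t}(\tilde x)|\,1_{\{|x-\tilde x|<\delta\}}\dd x\dd\tilde x
$$
is nonincreasing in $t$ for every bounded continuous $\psi\geq0$ on $e^\perp$. Divide by $\delta^{n+1}$ and let $\delta\to0$. By \cite{BBM}, the choice $\psi=1$ shows that $E^t$ has finite perimeter. By \cite{Da}, the limit is a fixed multiple of $P_\psi(E^t):=\int\psi\circ\pi_e\dd|D1_{E^t}|$. Hence
\begin{equation}\label{Pmono}
P_\psi(E^t)\leq P_\psi(E).
\end{equation}

Fix $\chi\in C_c(U_e)$ and a smooth $\psi$ with $0\leq\chi\leq\psi\leq1$, where $\psi$ vanishes near $\pi_e(\mathrm{Sing})$. For small $t$, no merging takes place near the support of $\chi$. Put $c_i:=(a_i+b_i)/2$ and $T(p):=p/\sqrt{1+|p|^2}$. Differentiating the areas of the graphs, and applying \eqref{Pmono} to $\psi-\chi$, we get
$$
P_\psi(E^t)-P_\psi(E)\leq-t\int\chi\sum_iw(c_i)\big(T(\nabla a_i)+T(\nabla b_i)\big)\cdot\nabla c_i\dd x'+o(t).
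$$
Since $DT$ is symmetric and $0\leq DT\leq I$, we have $(T(p)-T(q))\cdot(p-q)\geq|T(p)-T(q)|^2$. Also, $T$ is odd, $\pi_e\nu(y)=T(\nabla a_i)$ and $\pi_e\nu(z)=-T(\nabla b_i)$. Thus
$$
\big(T(\nabla a_i)+T(\nabla b_i)\big)\cdot\nabla c_i\geq\tfrac12|\pi_e(\nu(y)-\nu(z))|^2 .
$$

\emph{Lower bound.} Take a $C^1_c$ field $Y$ with $|Y|\leq1$ and $Y=\nabla d_E$ near the part of $\Sigma$ over the support of $\psi$. Regard $\psi$ as a function on $\R^n$. Then $P_\psi(E^t)\geq\int_{E^t}\dv(\psi Y)$, with equality at $t=0$. Since $\int\psi(1_{E^t}-1_E)=0$, and $\dv Y=H$ on that part of $\Sigma$,
\begin{align*}
P_\psi(E^t)-P_\psi(E)&\geq\int(1_{E^t}-1_E)\big(\dv(\psi Y)-\lambda\psi\big)\dd x\\
&\geq-2t\int\big(|H-\lambda|+|\nabla\psi|\big)\dd\mu-o(t).
\end{align*}

It remains to choose $\psi$. If $\mathrm{Sing}$ is empty, take $\psi=1$. Otherwise, cover $\mathrm{Sing}$ by finitely many small balls of radii $s_l$ with $\sum s_l^{n-3}$ arbitrarily small. Let $\psi$ be the product of the standard cut-off functions vanishing on their projections. A cylinder of radius $2s$ in the direction $e$ has $\mu$-measure at most $Cs^{n-2}$, with $C$ depending on $E$. So $\int|\nabla\psi|\dd\mu\leq C\sum s_l^{n-3}$ is arbitrarily small. Comparing the two bounds and letting $\chi$ increase to $1$ on $U_e$, we obtain the assertion.
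\end{proof}

\subsection{Local limits}

\begin{lemma}\label{L:limit}
Let $E_k$ be admissible with $|E_k|+P(E_k)\leq C$, and let $\int|H_k-\lambda|\dd\mu_k\to0$ for some $\lambda\in\R$. Then, along a subsequence, $E_k\to E$ in $L^1_{\rm loc}$ and $\mu_k\rightharpoonup|D1_E|$, where $E$ is either empty or a finite union of disjoint balls of radius $m/\lambda$.
\end{lemma}

\begin{proof}
Along a subsequence, $E_k\to E$ in $L^1_{\rm loc}$, and the images of $\mu_k$ under $x\mapsto(x,\nu_k(x))$ converge weakly to a measure $\V$ on $\R^n\times S^m$. By Allard's compactness theorem, the unoriented limit is an integral varifold. It is carried by a rectifiable set $M$ with $\Hm(M)<\infty$. Hence $\V$ is concentrated on
$$
\widetilde M:=\{(x,\nu)\colon x\in M,\ \nu\perp T_xM\}.
$$
It is absolutely continuous with respect to the finite measure $\widetilde{\mathcal H}$ given by $\Hm$ on each of the two copies of $M$ in $\widetilde M$. We say that $p=(x,\nu)$ \emph{lies on} a round sphere if $x$ belongs to the sphere and $\nu$ is its outer normal at $x$. Let $\mathcal R_p$ be the set of $q\in\widetilde M\setminus\{p\}$ such that $p$ and $q$ lie on a common sphere.

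\emph{Step 1: $\widetilde{\mathcal H}(\mathcal R_p)>0$ for $\V$-a.e.\ $p$.} Let $\dd e$ be the uniform probability measure on $S^m$. Let $\sigma_k$ be the measure on triples $(p,q,e)$ obtained by assigning to each chord $(y,z)$ of $E_k$ in the direction $e$ the triple
$$
\big((y,\nu_k(y)),\,(z,\nu_k(z)),\,e\big),
$$
and integrating with respect to $\dd x'\dd e$. The masses of $\sigma_k$ are bounded, so we may assume that $\sigma_k\rightharpoonup\sigma$. Since $\int|z-y|\dd\sigma_k=|E_k|$, long chords have uniformly small measure, and the marginals pass to the limit. By the area formula, the $(p,e)$-marginal of $\sigma$ is $(\nu\cdot e)_-\dd\V\dd e$, and the $(q,e)$-marginal is $(\nu\cdot e)_+\dd\V\dd e$.

Write $p=(y,\nu_y)$ and $q=(z,\nu_z)$. By Lemma \ref{L:chord} and the form of the marginals, $\sigma$-a.e.\ triple satisfies
$$
p,q\in\widetilde M,\qquad z=y+Le\ \ (L\geq0),\qquad\nu_y\cdot e<0<\nu_z\cdot e,\qquad\pi_e\nu_y=\pi_e\nu_z .
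$$
If $L=0$, then $\nu_z=-\nu_y$, and so $e=-\nu_y$. This happens only on a $\sigma$-null set. If $L>0$, then $y-R\nu_y=z-R\nu_z$ for $R=L/(2\nu_z\cdot e)$, so $q\in\mathcal R_p$. Thus, for $\V$-a.e.\ $p$, the radial projection of $\mathcal R_p$ from $y$ covers almost all of a hemisphere. This proves the claim.

\emph{Step 2: $\V$-a.e.\ $p$ lies on one of countably many spheres.} Call a sphere $S$ \emph{heavy} if $\Hm(S\cap M)>0$. Distinct spheres meet in $\Hm$-null sets, so there are only countably many heavy ones. Let $\mathcal A$ be the set of $p$ with $\widetilde{\mathcal H}(\mathcal R_p)>0$ that lie on no heavy sphere.

Take distinct $p=(y,\nu)$ and $p'=(y',\nu')$ in $\mathcal A$, and let $q=(z,\nu_z)\in\mathcal R_p\cap\mathcal R_{p'}$. There are $R,R'>0$ with
$$
z=y-R\nu+R\nu_z=y'-R'\nu'+R'\nu_z .
$$
If $R=R'$, then $z$ belongs to the unique sphere on which both $p$ and $p'$ lie, and this sphere is not heavy. If $R\neq R'$, then $\nu_z$ and $z$ are smooth functions of $(R,R')$, and $|\nu_z|=1$ becomes
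$$
|y-y'|^2-2R(y-y')\cdot\nu+2R'(y-y')\cdot\nu'+2RR'(1-\nu\cdot\nu')=0 .
$$
This polynomial in $(R,R')$ is nonzero because $p\neq p'$. Hence these points $z$ lie on countably many curves, which are $\Hm$-null as $m\geq2$. Therefore $\widetilde{\mathcal H}(\mathcal R_p\cap\mathcal R_{p'})=0$. A finite measure space cannot contain uncountably many sets of positive measure with pairwise null intersections. So $\mathcal A$ is countable, and hence $\V$-null.

\emph{Step 3.} Let $\mu_\infty$ be the weak limit of $\mu_k$. By Step 2, over $\mu_\infty$-a.e.\ point $x$ the measure $\V$ charges a single normal $\nu(x)$. Passing to the limit in the divergence theorem gives $-D1_E=\nu\mu_\infty$. Thus $\mu_\infty=|D1_E|$, and $\nu$ is the outer normal of $E$. We may now pass to the limit in \eqref{FV} and apply Theorem \ref{T:DM}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem {\rm\ref{T:cpt}}]
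Let $E_k$ and $\lambda_k$ satisfy the hypotheses with $\vep=1/k$. It suffices to find $N$ and $F_k\in\B_N$ such that, along a subsequence, $|E_k\sd F_k|\to0$ and $P(E_k)\to P_N$.

Divide $\R^n$ into unit cubes $Q$. The relative isoperimetric inequality gives
\begin{equation}\label{cube}
|E_k\cap Q|\leq C|E_k\cap Q|^{1/n}\mu_k(Q)\quad\mbox{if }|E_k\cap Q|\leq1/2 .
\end{equation}
Summing, we see that some cube contains a fixed amount of the volume of $E_k$. After translations, $E_k$ therefore has a local limit $E$ with $0<|E|<\infty$. Inserting in \eqref{FV} a field with $\int_E\dv X\neq0$, we find that $\lambda_k$ is bounded. So we may assume that $\lambda_k\to\lambda$, and $\lambda>0$ by Lemma \ref{L:limit}.

Passing to subsequences, select successively sequences of points $z^1_k,z^2_k,\dots$ with diverging mutual distances such that $E_k-z_k^j$ has a nonempty local limit $F^j$. By Lemma \ref{L:limit}, each $F^j$ is a finite union of balls of radius $m/\lambda$. Hence the selection stops after finitely many steps. Put $F_k:=\bigcup_j(F^j+z^j_k)$, and let $\mathcal Q_k$ be the family of cubes at distance at least $1$ from $F_k$. Then
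$$
\max_{Q\in\mathcal Q_k}\big(|E_k\cap Q|+\mu_k(Q)\big)\to0,
$$
since otherwise Lemma \ref{L:limit} would provide a further nonempty limit. The Michael--Simon inequality gives
$$
\mu_k(Q)\leq C\mu_k(Q)^{1/m}\int_{2Q}(1+|H_k|)\dd\mu_k .
$$
Summing this and \eqref{cube} over $\mathcal Q_k$, we find that the volume and the perimeter of $E_k$ in these cubes tend to zero. The other cubes stay within bounded distance of the points $z_k^j$, where Lemma \ref{L:limit} applies. Thus $|E_k\sd F_k|\to0$ and $P(E_k)-P(F_k)\to0$. In particular $|F_k|=|B_1|$, so $F_k\in\B_N$ for some $N$.
\end{proof}

\section{Quantitative gradient inequality}\label{S:GI}

We prove a refinement of part (ii) of Theorem \ref{T:GI}. The truncation and the field $Y$ in its statement will allow us to keep the optimal constant in the discrete scheme.

\begin{proposition}\label{P:GI}
Let $N\in\N$ and $d,\kappa>0$. There are $\delta>0$ and $C_*=C_*(n,d)$ with the following property. Let $F$ be a union of $N$ unit balls at mutual distance at least $d$, and let $E$ be admissible with
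$$
|E|=|F|,\qquad|E\sd F|\leq\delta,\qquad P(E)\leq P(F)+\delta .
$$
Then there is $Y\in C^1_c(\R^n;\R^n)$ with $|Y|\leq1$ and $|\dv Y|\leq C_*$ such that, for all $\lambda\in\R$ and $f:=H-\lambda$,
\begin{equation}\label{GI}
P(E)-P(F)\leq\frac1{2(n+1)}\int\min\{f^2,1\}\,Y\cdot\nu\dd\mu+\kappa\int f^2\dd\mu .
\end{equation}
\end{proposition}

In analogy with \cite{AM}, we keep the norm of $L^2(\mu)$, pass to the limiting operator by compactness, and estimate with its least positive eigenvalue. The min-max comparison of eigenvalues in \cite{AM} is replaced by a blow-up argument, which uses a Lipschitz approximation in the manner of Allard \cite{Al} and Brakke \cite{Bra}.

\subsection{Setting}

Put $\rho:=\min\{d,1\}/8$. Let $x_i$ be the barycenter of the part of $E$ lying within distance $2\rho$ of the $i$-th ball of $F$. For small $\delta$, it is close to the center of that ball. Let $\xi$ be the signed distance from $\bigcup_i\partial B_1(x_i)$, negative inside the balls. The set $\{|\xi|<\rho\}$ consists of $N$ disjoint annuli. On the $i$-th one, put
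$$
\omega:=\frac{x-x_i}{|x-x_i|},\qquad\theta^2:=1-(\nu\cdot\omega)^2,
$$
and set $\theta:=0$ outside the annuli. We regard $\omega$ also as a map into the disjoint union $\Sp$ of $N$ copies of $S^m$. Fix $\chi\in C^\infty_c(-\rho,\rho)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-\rho/2,\rho/2]$, and define $Y:=\chi(\xi)\omega$. For $\zeta\in C^1_c(-\rho,\rho)$, we have
\begin{equation}\label{divrad}
\dv_\Sigma(\zeta(\xi)\omega)=\zeta'(\xi)\theta^2+\zeta(\xi)\frac{m-\theta^2}{1+\xi}.
\end{equation}

Suppose that the proposition is false. Then \eqref{GI} fails for this $Y$ along sequences $E_k,F_k,\lambda_k$ with $\delta=1/k$. We drop the index $k$; limits and the symbol $o(\cdot)$ refer to $k\to\infty$. Put
$$
\vep^2:=\int f^2\dd\mu,\qquad\T:=\int\theta^2\dd\mu .
$$
By lower semicontinuity of the perimeter near each ball, $P(E)\to NP(B_1)$. Moreover, near each ball the translate of $\mu$ by $-x_i$ converges weakly to the area measure of $S^m$, and $\mu(\{|\xi|\geq s\})\to0$ for every $s>0$. Also,
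$$
\int(1-Y\cdot\nu)\dd\mu=P(E)-\int_E\dv Y\dd x\to0 .
$$
It follows that $\T\to0$ and $\mu(\{Y\cdot\nu<0\})\to0$. The failure of \eqref{GI} now forces $\vep\to0$. Taking $X=Y$ in \eqref{FV} and using \eqref{divrad}, we get $\lambda\to m$.

\subsection{Comparison of the moving measure with the fixed one}

For a function $g$ on $\Sp$, let $E_g$ be the union of the sets $\{x_i+s\omega\colon0\leq s<1+g(\omega)\}$.

\begin{lemma}\label{L:lip}
There is $\theta_0=\theta_0(n)>0$ such that the following holds for large $k$. There are a $1$-Lipschitz function $g$ on $\Sp$ with $\|g\|_\infty\to0$, and Borel sets $Z\subset\Sigma$ and $K\subset\Sp$, such that:
\begin{enumerate}
\item[(a)] $\mu(Z)\leq o(1)\vep^2$ and $\sup_{\Sigma\setminus Z}|\xi|\to0$;
\item[(b)] the graph $\Gamma:=\{x_i+(1+g(\omega))\omega\colon\omega\in K\}$ is contained in $\Sigma\setminus Z$, and $\nu\cdot\omega>0$ on $\Gamma$;
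\item[(c)] the error $b:=\mu(\Sigma\setminus\Gamma)+\Hm(\Sp\setminus K)+|E\sd E_g|$ satisfies
$$
b\leq C\int_{\{\theta^2>\theta_0\}}\theta^2\dd\mu+C\mu(Z).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By a diagonal argument, choose $R=R_k\to0$ so slowly that
\begin{equation}\label{top}
\sup_x\mu(B_R(x))\leq(1+o(1))\alpha_mR^m,\qquad\mu(\{|\xi|\geq R^2\})\leq R^{2m+1}.
\end{equation}
Let $Z$ consist of $\mathrm{Sing}$ and of the points $x\in\Sigma$ for which
$$
\int_{B_s(x)}|f|\dd\mu>R^{-1/2}\mu(B_s(x))\quad\mbox{for some }s\leq R.
$$
By the Cauchy--Schwarz inequality and Besicovitch's covering theorem, $\mu(Z)\leq CR\vep^2$. For $x\in\Sigma\setminus Z$, apply Lemma \ref{L:mono} with $\Lambda=R^{-1/2}+|\lambda|$. Since $\Lambda R\to0$, we obtain, uniformly in $x$ and $s\leq R$,
\begin{equation}\label{dens}
\mu(B_s(x))=(1+o(1))\alpha_ms^m,\qquad\int_{B_s(x)}((z-x)\cdot\nu)^2\dd\mu\leq o(1)s^{m+2}.
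\end{equation}
Taking $s=R^2$ and comparing with \eqref{top}, we see that $|\xi(x)|\leq2R^2$. This proves (a).

Let $G$ be the set of $x\in\Sigma\setminus Z$ such that $\int_{B_s(x)}\theta^2\dd\mu\leq2\theta_0\,\mu(B_s(x))$ for all $s\leq R$. If this condition fails on a ball, then $\theta^21_{\{\theta^2>\theta_0\}}$ has average greater than $\theta_0$ on that ball. So Besicovitch's theorem gives
$$
b_0:=\mu(\Sigma\setminus G)\leq C\int_{\{\theta^2>\theta_0\}}\theta^2\dd\mu+\mu(Z).
$$

Let $x,y\in G$ with $0<s:=2|x-y|\leq R$. For $z\in\Sigma\cap B_s(x)$, one of the vectors $\pm\nu(z)$ is within $\sqrt2|\theta(z)|+Cs$ of $\omega(x)$. Hence \eqref{dens} yields
$$
\int_{B_s(x)}((z-x)\cdot\omega(x))^2\dd\mu\leq(C\theta_0+o(1))s^{m+2}.
$$
If $|(y-x)\cdot\omega(x)|>s/10$, then by \eqref{dens} the ball $B_{s/20}(y)$ alone contributes at least $cs^{m+2}$ to this integral. This is impossible when $\theta_0$ is small. Therefore $|\xi(x)-\xi(y)|\leq|x-y|/4$ for large $k$. The same bound holds if $2|x-y|>R$, because $|\xi|\leq2R^2$ on $G$. Consequently $G$ is the graph of a $1$-Lipschitz function on a subset of $\Sp$. We extend it to a $1$-Lipschitz function $g$ on $\Sp$ with $\|g\|_\infty\leq2R^2$.

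The boundary of $E$ in $\{|\xi|>\rho/2\}$ has area at most $b_0$. The relative isoperimetric inequality in balls and annuli thus gives
\begin{equation}\label{inout}
|\{\xi<-\rho/2\}\setminus E|+|\{\rho/2<\xi<\rho\}\cap E|\leq Cb_0 .
\end{equation}
The Sobolev inequality, applied to $1_E$ times a cut-off function, then gives $|\{\xi\geq\rho\}\cap E|\leq Cb_0$.

To each $\omega\in\Sp$ associate the radial segment crossing the annulus in that direction. Let $K$ be the set of $\omega$ whose segment meets $\Sigma$ exactly once, at a point of $G$ where $\nu\cdot\omega>0$. The segments meeting $\Sigma\setminus G$ correspond to a set of directions of measure at most $Cb_0$. Any other segment meets $\Sigma$ at most once, and then transversally, since $\theta^2\leq2\theta_0<1$ on $G$. If its direction is not in $K$, then either its outer quarter lies in $E$, or its inner quarter lies outside $E$. So \eqref{inout} implies $\Hm(\Sp\setminus K)\leq Cb_0$. Since $G$ is a Lipschitz graph, also $\mu(G\setminus\Gamma)\leq Cb_0$. Finally, $E$ and $E_g$ agree on the segments with $\omega\in K$, and hence $|E\sd E_g|\leq Cb_0$.
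\end{proof}

\subsection{Linearization}

We identify $\Gamma$ with $K$, and write $\dd\omega$ for the area measure of $\Sp$. With $W:=\sqrt{(1+g)^2+|\nabla g|^2}$, we have a.e.\ on $\Gamma$
\begin{equation}\label{graph}
\dd\mu=(1+g)^{m-1}W\dd\omega,\qquad\nu\cdot\omega\dd\mu=(1+g)^m\dd\omega,\qquad\theta^2=\frac{|\nabla g|^2}{W^2}.
\end{equation}
Put $\tilde f:=(1+g)^mf$ on $K$ and $\tilde f:=0$ elsewhere, and define
$$
\eta^2:=\vep^2+\T+\|g\|_{L^2(\Sp)}^2+(\lambda-m)^2\to0 .
$$
Lemma \ref{L:lip} and \eqref{graph} give $b+\|\nabla g\|_{L^2(\Sp)}^2\leq C\eta^2$. Note that $\eta>0$, since otherwise both sides of \eqref{GI} would vanish. Along a subsequence,
$$
\frac g\eta\rightharpoonup u\ \mbox{ in }H^1(\Sp),\qquad\frac{\tilde f}\eta\rightharpoonup\phi\ \mbox{ in }L^2(\Sp),\qquad\frac{\lambda-m}\eta\to\ell,\qquad\frac\vep\eta\to a .
$$
Moreover, $g/\eta\to u$ strongly in $L^2(\Sp)$. Since $|E\sd E_g|=O(\eta^2)$, the volume constraint and the choice of the barycenters give
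\begin{equation}\label{orth}
\int_\Sp u\dd\omega=0,\qquad\int_{S^m}u\,\omega\dd\omega=0\ \mbox{ on each component of }\Sp .
\end{equation}

\begin{lemma}\label{L:lin}
It holds that
\begin{gather}
-\Delta u-mu=\ell+\phi\ \mbox{ on }\Sp,\label{lin}\\
\T/\eta^2\to\int_\Sp|\nabla u|^2\dd\omega,\label{Tconv}\\
\int_{\{\theta^2>\eta\}}\theta^2\dd\mu+b=o(\eta^2).\label{equi}
\end{gather}
\end{lemma}

\begin{proof}
For $\varphi\in C^\infty(\Sp)$, take $X=\varphi(\omega)Y$ in \eqref{FV}. The set $\Sigma\setminus\Gamma$ contributes $O(b+\vep\sqrt b)=O(\eta^2)$. The flow of $X$ moves the graph of $g$ to that of $g+t\varphi$. Differentiating the area element in \eqref{graph}, we obtain
$$
\int_K\big(m(1+g)^{m-1}\varphi+\nabla g\cdot\nabla\varphi\big)\dd\omega=\int_K\big(\lambda(1+g)^m+\tilde f\big)\varphi\dd\omega+O(\eta^2).
$$
We may replace $K$ by $\Sp$ with an error $O(b)$. Expanding in $g$ and dividing by $\eta$, we arrive at \eqref{lin}.

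Next take $X=\xi Y$ in \eqref{FV} and use \eqref{divrad}. By (a) of Lemma \ref{L:lip}, the set $Z$ contributes $o(\eta^2)$ to every term, and also to $\T$. Outside $Z$ we have $X=\xi\omega$ and $\xi=o(1)$. So the terms containing the factor $\xi$ may be restricted to $\Gamma$, with an error $o(1)(b+\vep\sqrt b)=o(\eta^2)$. By \eqref{graph} and $\|g\|_\infty\to0$,
$$
\T+m\int_\Sp g(1+g)^{m-1}\dd\omega=\int_\Sp\big(\lambda(1+g)^m+\tilde f\big)g\dd\omega+o(\eta^2).
$$
Hence $\T/\eta^2\to\int_\Sp(mu^2+(\ell+\phi)u)\dd\omega$. By \eqref{lin}, this is \eqref{Tconv}.

Finally, let $K'$ be the part of $K$ where $\theta^2\leq\eta$. Then $\Hm(\Sp\setminus K')\leq C(b+\T/\eta)\to0$, and so $1_{K'}\nabla g/\eta\rightharpoonup\nabla u$ in $L^2(\Sp)$. On $K'$ we have $\theta^2\dd\mu=(1+o(1))|\nabla g|^2\dd\omega$. Therefore
$$
\liminf\eta^{-2}\int_{\{\theta^2\leq\eta\}}\theta^2\dd\mu\geq\int_\Sp|\nabla u|^2\dd\omega .
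$$
Together with \eqref{Tconv}, this bounds the first term in \eqref{equi}. The bound for $b$ then follows from (a) and (c) of Lemma \ref{L:lip}.
\end{proof}

\subsection{The spectral estimate}

\begin{proof}[Proof of Proposition {\rm\ref{P:GI}}]
Integrating \eqref{lin} and using \eqref{orth}, we see that $\ell+\phi$ has mean zero on $\Sp$. Thus $\|\ell+\phi\|_{L^2}\leq\|\phi\|_{L^2}\leq a$. The eigenvalues of $-\Delta-m$ on $S^m$ are $-m,\,0,\,n+1,\dots$ in increasing order, and its kernel consists of the linear functions.

If $a=0$, then $\phi=0$ and $\ell=0$, so $u=0$ by \eqref{lin} and \eqref{orth}. This is impossible, because \eqref{Tconv} and the definition of $\eta$ give $a^2+\|u\|_{H^1}^2+\ell^2=1$. Hence $a>0$.

On $\Gamma$ we have $1-\nu\cdot\omega=\theta^2/(1+\nu\cdot\omega)$. By \eqref{graph} and \eqref{equi},
$$
P(E)\leq\int_\Sp(1+g)^m\dd\omega+\frac\T2+o(\eta^2),\qquad|E|=\frac1n\int_\Sp(1+g)^n\dd\omega+o(\eta^2).
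$$
We subtract $m|E|=m|F|$ and use $(1+g)^m-\frac mn(1+g)^n=\frac1n-\frac m2g^2+O(|g|^3)$. This gives
\begin{equation}\label{upper}
\limsup\frac{P(E)-P(F)}{\eta^2}\leq\frac12\int_\Sp(|\nabla u|^2-mu^2)\dd\omega\leq\frac{\|\phi\|_{L^2}^2}{2(n+1)} .
\end{equation}
For the last inequality, expand \eqref{lin} in eigenfunctions and discard the modes with nonpositive eigenvalues.

On the other hand, $\int_{\{|f|>1\}}|f|\dd\mu\leq\vep^2=o(\eta)$. So $\tilde f1_{\{|f|\leq1\}}/\eta$ also converges weakly to $\phi$. Using \eqref{graph} on $\Gamma$, and $\mu(\Sigma\setminus\Gamma)=o(\eta^2)$, we find that
$$
\liminf\eta^{-2}\int\min\{f^2,1\}\,Y\cdot\nu\dd\mu\geq\|\phi\|_{L^2}^2 .
$$
Combined with \eqref{upper}, the failure of \eqref{GI} yields $\kappa a^2\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T:GI}}]
Part (ii) follows from Proposition \ref{P:GI} by scaling, with $\lambda=\bar H$ and $Y\cdot\nu\leq1$. For (i), there is nothing to prove unless $\|H-\bar H\|_{L^2(\mu)}$ is small. In that case Theorem \ref{T:cpt} applies, the bound $P(E)\leq P_2-\delta$ forces $N=1$, and (ii) gives \eqref{PL}.

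Two separate balls of almost equal radii show that (i) fails for $\delta=0$. For the constant in (ii), rescale so that the balls have radius $1$. Replace one sphere by the graph of $tu+O(t^2)$, keeping its volume, where $u$ is a spherical harmonic of degree two with $\|u\|_{L^2}=1$. Then the perimeter increases by $(n+1)t^2/2+o(t^2)$, while $\int(H-\bar H)^2\dd\mu=(n+1)^2t^2+o(t^2)$.
\end{proof}

\section{Rate of convergence}\label{S:rate}

Let $E(t)$ be a flat flow obtained along $h=h_j\to0$. We write $E_k:=E^h_k$ and $p_h(t):=P(E^h(t))$. By minimality,
\begin{equation}\label{step}
P(E_{k+1})+h^{-1}D(E_{k+1},E_k)\leq P(E_k).
\end{equation}
After passing to a subsequence, $p_h$ converges pointwise to a nonincreasing function $p$, and $P(E(t))\leq p(t)$. Summing \eqref{L1} with $\ell=\beta h$ and using \eqref{step}, we have
$$
|E^h(t)\sd E^h(s)|\leq C\beta(t-s+h)+\beta^{-1}(p_h(s)-p_h(t))
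$$
for $1\leq s<t$ and $0<\beta\leq h^{-1/2}$. Hence $E^h(t)\to E(t)$ in $L^1$ locally uniformly for $t\geq1$, and
\begin{equation}\label{holder}
|E(t)\sd E(s)|\leq C\sqrt{(t-s)(p(s)-p(t))}\quad\mbox{for }1\leq s<t.
\end{equation}

\subsection{The limit set}

\begin{proof}[Proof of {\rm(i)} of Theorem {\rm\ref{T:flow}}]
By \eqref{EL}, \eqref{L2} and \eqref{step},
$$
\int_T^{T+1}\!\!\int_{\partial E^h(t)}(H-\bar H)^2\dd\Hm\dd t\leq C\big(p_h(T-1)-p_h(T+2)\big).
$$
Fix $\delta>0$. If $T$ is large, then for all small $h$ there is $t_h\in[T,T+1]$ at which Theorem \ref{T:cpt} applies. Thus
$$
|E^h(t_h)\sd F|+|p_h(t_h)-P_N|\leq\delta\quad\mbox{for some }N\mbox{ and }F\in\B_N .
$$
The numbers $P_N$ form a discrete set and $\delta$ is arbitrary. So $p(t)$ decreases to $P_N$ for a single $N$, and this is the $N$ above once $\delta$ is small. By \eqref{holder}, $\inf_{F\in\B_N}|E(T)\sd F|\to0$ as $T\to\infty$. Lower semicontinuity of the perimeter, applied near each cluster of balls after a translation, gives $\liminf P(E(t))\geq P_N$. Since $P(E(t))\leq p(t)$, the proof is complete.
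\end{proof}

\subsection{Dissipation in one step}

The constant in \eqref{L2} is not optimal. The next lemma replaces it by the correct one for the main term of \eqref{GI}.

\begin{lemma}\label{L:calib}
Let $G$ be a minimizer of \eqref{min}, and put $f:=-d_E/\tau$. If $Y\in C^1_c(\R^n;\R^n)$ satisfies $|Y|\leq1$ and $|\dv Y|\leq C_*$, then
$$
\int_{\partial G}\min\{f^2,1\}\,Y\cdot\nu\dd\Hm\leq2(1+C_*\tau)\frac{D(G,E)}{\tau^2}.
$$
\end{lemma}

\begin{proof}
Put $\Phi_\pm:=\frac12\min\{(d_E)_\pm,\tau\}^2$. These functions are Lipschitz, and
$$
|\dv(\Phi_\pm Y)|\leq(1+C_*\tau)(d_E)_\pm\quad\mbox{a.e.}
$$
By the divergence theorem,
$$
\int_{\partial G}(\Phi_++\Phi_-)Y\cdot\nu\dd\Hm=\int_G\dv(\Phi_+Y)\dd x-\int_{\R^n\setminus G}\dv(\Phi_-Y)\dd x .
$$
The right-hand side is at most $(1+C_*\tau)D(G,E)$. Finally, $\Phi_++\Phi_-=\frac{\tau^2}2\min\{f^2,1\}$.
\end{proof}

We also use De Giorgi's variational interpolation (see \cite[Chapter 3]{AGS}). Fix $k\geq1$. For $0<\tau\leq h$, let $G_\tau$ be a minimizer of \eqref{min} with $E=E_k$, taking $G_h=E_{k+1}$, and put $D_\tau:=D(G_\tau,E_k)$. Comparing the minimizers for two values of $\tau$ shows that $D_\tau$ is nondecreasing in $\tau$, and that
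\begin{equation}\label{order}
P(E_{k+1})\leq P(G_\tau)\leq P(E_k).
\end{equation}
The minimum value in \eqref{min} is at most $P(E_k)$. It is concave in $1/\tau$, and its derivative in $\tau$ is $-D_\tau/\tau^2$ almost everywhere. Therefore
\begin{equation}\label{DG}
P(E_k)-P(E_{k+1})\geq\frac{D_h}h+\int_0^h\frac{D_\tau}{\tau^2}\dd\tau .
\end{equation}
Moreover, $D_\tau\leq\tau P(E_0)$, so \eqref{L1} gives $|G_\tau\sd E_k|\leq C\sqrt h$.

\subsection{Exponential convergence}

\begin{proof}[Proof of {\rm(ii)} of Theorem {\rm\ref{T:flow}}]
Dividing lengths by $r_N$ and times by $r_N^2$, we may assume that the balls have radius $1$. We continue to write $d$ and $P_N$ for the rescaled quantities. Fix $\kappa\in(0,1)$, and take $\delta$ from Proposition \ref{P:GI}. Let $\delta_1\in(0,\delta/2)$ be a number to be chosen below. By \eqref{sep} and the proof of (i), there are $T\geq1$ and a union $F$ of $N$ unit balls at mutual distance at least $d$ such that
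$$
|E(T)\sd F|\leq\delta/4,\qquad p(T)\leq P_N+\delta_1 .
$$
Let $T'>T$ be any time such that $|E(t)\sd F|\leq\delta/2$ on $[T,T']$.

Let $h$ be small and let $[kh,(k+1)h]\subset[T,T']$. Then all the sets $G_\tau$ satisfy the hypotheses of Proposition \ref{P:GI}. We apply it with $\lambda$ from \eqref{EL}. By \eqref{order}, Lemma \ref{L:calib} and \eqref{L2},
$$
P(E_{k+1})-P_N\leq P(G_\tau)-P_N\leq A_h\frac{D_\tau}{\tau^2},\qquad A_h:=\frac{1+C_*h}{n+1}+C_1\kappa,
$$
where $C_1$ is the constant in \eqref{L2} and does not depend on $\kappa$. Inserting this in both terms of \eqref{DG}, we get
$$
P(E_{k+1})-P_N\leq(1+2h/A_h)^{-1}\big(P(E_k)-P_N\big).
$$
We iterate and let $h\to0$. With $\gamma:=\big(\frac1{n+1}+C_1\kappa\big)^{-1}$, we obtain
\begin{equation}\label{decay}
0\leq p(t)-P_N\leq\delta_1e^{-2\gamma(t-T)}\quad\mbox{for }T\leq t\leq T'.
\end{equation}
Summing \eqref{holder} over intervals of length at most $1$ then gives
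\begin{equation}\label{cauchy}
|E(t)\sd E(s)|\leq C_2\sqrt{\delta_1}\,e^{-\gamma(s-T)}\quad\mbox{for }T\leq s\leq t\leq T',
\end{equation}
where $C_2$ is independent of $\delta_1$, $T$ and $T'$.

Choose $\delta_1$ so that $C_2\sqrt{\delta_1}\leq\delta/8$. Then $|E(t)\sd F|\leq3\delta/8$ on $[T,T']$. Since $t\mapsto E(t)$ is continuous in $L^1$, the time $T'$ can be taken arbitrarily large. Thus \eqref{decay} and \eqref{cauchy} hold on $[T,\infty)$. In particular, $E(t)$ converges in $L^1$ to a set $F_\infty$, which is a union of $N$ disjoint unit balls by (i). Since $\gamma\to n+1$ as $\kappa\to0$, both estimates in (ii) follow on returning to the original scale.

Finally, if $P(E_0)<P_2$, then $P_N\leq P(E_0)$ forces $N=1$. In that case \eqref{sep} is contained in (i).
\end{proof}

\end{document}
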